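\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\z}{\pmb{z}}
\newcommand{\ba}{\pmb{a}}
\newcommand{\bb}{\pmb{b}}
\newcommand{\bu}{\pmb{u}}
\newcommand{\bv}{\pmb{v}}
\newcommand{\bT}{\pmb{T}}
\newcommand{\bH}{\pmb{H}}
\newcommand{\bU}{\pmb{U}}
\newcommand{\bW}{\pmb{W}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mJ}{\mathcal{J}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mU}{\mathcal{U}}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\dist}{\mathrm{dist}}
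\newcommand{\nm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Nm}[1]{\Big\lVert#1\Big\rVert}

\begin{document}
\title{Spectral Norm of Random Toeplitz Matrices: Arbitrary Independent Diagonals and Bounded Mean Oscillation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to absolute constants, the expected spectral norm of every random Toeplitz matrix with independent centered diagonals, whatever their sizes and distributions. It is the expected Euclidean norm of the first row plus the largest expected supremum in an explicit family of scalar random Fourier series. This gives a necessary and sufficient condition for a random power series to have bounded mean oscillation, a question that goes back to Sledd (Michigan Math.\ J., 28:259--266, 1981). The main tool is an inequality for vector-valued random Fourier series, due to Fernique for Gaussian coefficients and to Bednorz and Lata{\l}a for random signs, which we prove for all independent centered coefficients. We also find the exact order of the spectral norm that governs low-rank Toeplitz matrix restoration from rank-one measurements.
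\end{abstract}

\section{Introduction}

Random Toeplitz matrices appear whenever a stationary covariance, or a signal with a few spectral spikes, is estimated from random data \cite{CCG,CQXY,ELMM}. Their spectral norm is the estimation error in the first case. In the second it controls the width of the descent cone of the nuclear norm, and hence the number of measurements.

Our starting point is the work of Huang and Li \cite{HL} on restoring an $n\times n$ Toeplitz matrix of rank $r$ from $m$ rank-one subgaussian measurements. They reduce the problem to the spectral norm of
\begin{equation}\label{W}
\bW=\sum_{s=1}^{m}\mathcal{T}\big(\pmb{\xi}_s\pmb{\xi}_s^{\mathsf T}\big)-m\pmb{I}_n,
\end{equation}
where the $\pmb{\xi}_s$ are the sensing vectors and $\mathcal{T}$ averages each diagonal. As $m\to\infty$, the diagonals of $\bW/\sqrt m$ become independent Gaussian variables, with variance $1/k$ on a diagonal of length $k<n$. Sparse sensor arrays lead to far less regular variances, and missing data or outliers lead to distributions far from Gaussian.

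We therefore consider the following general model. We label diagonals by their length, and for $\z=(z_1,\ldots,z_n)\in\CC^n$ we put
\begin{equation*}
\bT(\z)=\big(z_{n-|i-j|}\big)_{i,j=1}^{n}.
\end{equation*}
Thus $z_n$ fills the main diagonal and $z_1$ sits in two corners. We set $z_k=0$ for $k>n$. The $z_k$ will be independent, integrable and centered, and nothing else is assumed.

Let us recall what is known. For diagonals of equal size the norm has order $\sqrt{n\log n}$, by Meckes \cite{Meckes} and Adamczak \cite{Adamczak}, and Sen and Vir\'ag \cite{SV} found the limiting constant. The usual upper bound is the maximum of the symbol, or the norm of a circulant matrix containing $\bT(\z)$. Huang and Li obtain $m\gtrsim r\log^2n$ in this way. The same order appears for Hankel matrices in \cite{CQXY}; see \cite{WCXY} for a recent account. For unequal diagonals the symbol can overestimate the norm by an unbounded factor. The free probability bounds of \cite{BBvH} do not repair this: for the variances $1/k$ they give $\log n$, whereas the truth is $\sqrt{\log n}$. In contrast, the norm of a Gaussian matrix with independent \emph{entries} is known up to constants for every variance profile \cite{LvHY}.

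The same question is classical in function theory. By the theorems of Nehari and Fefferman, the norm of a triangular Toeplitz matrix is comparable to the $\BMO$ norm of a polynomial. A random power series $\sum\pm a_kw^k$ lies almost surely in the Hardy space $H^p$, $p<\infty$, exactly when $\sum|a_k|^2<\infty$. Marcus and Pisier \cite{MP} characterized when it is bounded, and Gao \cite{Gao} when it is a Bloch function. For $\BMO$, conditions were given by Sledd \cite{Sledd} and Duren \cite{Duren}. The closest earlier work is that of Nishry and Paquette \cite{NP}. For Gaussian coefficients they proved that $\sum_j\sup_{l\ge j}\sigma_l^2<\infty$ is sufficient, where $\sigma_l^2=\sum_{2^l\le k<2^{l+1}}|a_k|^2$. They deduced a norm bound for Gaussian Hankel matrices, which is sharp for the variances $1/k$. They also showed that a Gaussian series can have bounded but not vanishing mean oscillation. As far as we know, the following has remained open even for Gaussian variables.

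\medskip
\noindent\textbf{Problem.} Determine $\E\nm{\bT(\z)}_{op}$ up to absolute constants. Characterize the random power series with independent symmetric coefficients that have bounded mean oscillation.
\medskip

We solve it by replacing the symbol with a family of weighted symbols. Let $\mU$ be the set of finitely supported nonnegative sequences $\bu=(u_q)_{q\ge0}$ with $u_0=0$ and $\sum_qu_q^2\le1$. Throughout, $L$ and $M$ range over $\{1,2,4,\ldots\}$. Define
\begin{equation}\label{Lambda}
\Lambda_L(\z)=\sup_{\bu\in\mU}\ \E\max_{\theta}\Big|\sum_{k\ge1}u_{\lfloor k/L\rfloor}\,z_ke^{\ii k\theta}\Big|.
\end{equation}
In words, we cut the coefficients into blocks of length $L$, discard the first block, and give each remaining block a deterministic weight. The supremum over the weights is \emph{outside} the expectation. The symbols $\lesssim$ and $\asymp$ hide only absolute constants.

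\begin{theorem}\label{main}
For every $n$ and all independent, integrable, centered complex random variables $z_1,\ldots,z_n$,
\begin{equation}\label{formula}
\E\nm{\bT(\z)}_{op}\asymp\E\nm{\z}_{\ell_2}+\max_{L\le n}\Lambda_L(\z).
\end{equation}
\end{theorem}

\begin{remark}
The proof gives the same formula for the upper triangular part of $\bT(\z)$. A nonsymmetric Toeplitz matrix with independent centered diagonals is the sum of two independent triangular parts. By Jensen's inequality its expected norm is comparable to the sum of theirs. Reversing the columns covers Hankel matrices.
\end{remark}

The expectation in \eqref{Lambda} concerns a scalar random Fourier series, and Talagrand \cite[Chapter 7]{Tal} has expressed such quantities through the distributions of the coefficients in full generality. We spell out the case of finite variance. Let $\mu$ be normalized Lebesgue measure on $\TT=\R/2\pi\mathbb{Z}$. For a finitely supported sequence $\bb$ and any sequence $\ba$, put
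\begin{gather*}
\mJ(\bb)=\nm{\bb}_{\ell_2}+\int_0^\infty\sqrt{\log\frac{1}{\mu\{\theta:\sum_k|b_k|^2|e^{\ii k\theta}-1|^2\le t^2\}}}\;dt,\\
\Gamma_L(\ba)=\sup_{\bu\in\mU}\mJ\big((u_{\lfloor k/L\rfloor}a_k)_k\big).
\end{gather*}

\begin{corollary}\label{cor}
Let $z_k=a_k\xi_k$, where the $a_k$ are deterministic and the $\xi_k$ are independent with
\begin{equation}\label{mom}
\E\xi_k=0,\qquad\E|\xi_k|^2\le1,\qquad\E|\xi_k|\ge\kappa>0.
\end{equation}
Then
\begin{equation*}
\kappa\Big(\nm{\ba}_{\ell_2}+\max_L\Gamma_L(\ba)\Big)\lesssim\E\nm{\bT(\z)}_{op}\lesssim\nm{\ba}_{\ell_2}+\max_L\Gamma_L(\ba).
\end{equation*}
If $|a_k|$ is nonincreasing, then $\max_L\Gamma_L(\ba)\asymp\max_k|a_k|\sqrt{k\log 2k}$.
\end{corollary}

Since the constants in \eqref{formula} do not depend on $n$, we can pass to infinite series. Write BMOA for the space of $H^2$ functions whose boundary values have bounded mean oscillation, and VMOA for the closure of the polynomials in BMOA.

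\begin{theorem}\label{bmo}
Let $(z_k)_{k\ge1}$ be independent symmetric complex random variables. Put $\tilde z_k=z_k\mathbf 1_{\{|z_k|\le1\}}$ and $F(w)=\sum_{k\ge1}z_kw^k$. Then $F\in\mathrm{BMOA}$ almost surely if and only if
\begin{equation}\label{crit}
\sum_k\E\min\{|z_k|^2,1\}<\infty\qquad\text{and}\qquad\sup_L\Lambda_L(\tilde{\z})<\infty.
\end{equation}
Moreover, $F\in\mathrm{VMOA}$ almost surely if and only if the first condition holds and $\Lambda_L(\tilde{\z})\to0$ as $L\to\infty$. When $z_k=a_k\xi_k$ and \eqref{mom} holds, the first condition becomes $\ba\in\ell_2$, and $\Lambda_L(\tilde{\z})$ can be replaced by $\Gamma_L(\ba)$.
\end{theorem}

In particular, the answer is the same for Gaussian, Rademacher and Steinhaus coefficients. For nonincreasing $|a_k|$ it reads
\begin{equation*}
\sum_k\pm a_kw^k\in\mathrm{BMOA}\ \text{a.s.}\quad\Longleftrightarrow\quad\ba\in\ell_2\ \text{ and }\ a_k=O\big((k\log k)^{-1/2}\big),
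\end{equation*}
with $o$ in place of $O$ for VMOA; see \eqref{mono}. For general profiles the weights $\bu$ are indispensable. In Remark \ref{example} the first row and each single block contribute at most $h$, the symbol has size $h^2$, and the norm has order $h^{3/2}$.

As a by-product, Section \ref{back} shows that $\E\nm{\bW}_{op}$ has order $\sqrt{m\log n}$ for $m\ge\log n$. This needs only a square function bound of the kind used in \cite{Sledd,NP}. We do not address sharp constants or multilevel Toeplitz matrices.

Theorem \ref{main} has three ingredients. The first is Theorem \ref{fourier}, which splits the supremum of a vector-valued random Fourier series into its size at one point and the supremum of a scalar series. It was known for fixed vectors multiplied by Gaussian variables or by signs \cite{Fernique,BL}. To reach all distributions, we show that keeping a random half of the coefficients preserves metric entropy at every scale with overwhelming probability. The second ingredient is to apply this theorem to the mean oscillation at a single point, whose expectation is controlled by the Hardy--Littlewood maximal theorem. The third is a description of the resulting scalar series by blocks. Here we follow the proof of Fefferman's criterion for $\BMO$ functions with nonnegative Fourier coefficients \cite{SS}.

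\section{Proofs}

We first fix notation. Let $\chi_k(\theta)=e^{\ii k\theta}$, let $\nm{\cdot}_\infty$ be the supremum norm on $\TT$, and put $N_j=2^{2^j}$. The $\varepsilon_k$ are independent random signs, independent of everything else. For $\bb\in\CC^n$ define
\begin{gather*}
\mP(\bb)=\E\Nm{\sum_k\varepsilon_kb_k\chi_k}_\infty,\qquad
d_{\bb}(s,t)=\Big(\sum_k|b_k|^2|\chi_k(s)-\chi_k(t)|^2\Big)^{1/2},\\
e_j(\bb)=\min_{S\subset\TT,\ |S|\le N_j}\ \max_{t\in\TT}d_{\bb}(t,S),\qquad
\Sigma(\bb)=\sum_{j\ge0}2^{j/2}e_j(\bb).
\end{gather*}
The functional $\mP$ is a norm, and $\mP(\bb)\le\nm{\bb}_{\ell_1}$. The sum $\Sigma(\bb)$ is finite because $d_{\bb}$ is Lipschitz. Since $|d_{\bb}-d_{\bb'}|\le2\nm{\bb-\bb'}_{\ell_2}$, we have
\begin{equation}\label{lip}
e_j(\bb)\le2\nm{\bb}_{\ell_2},\qquad|e_j(\bb)-e_j(\bb')|\le2\nm{\bb-\bb'}_{\ell_2}.
\end{equation}
Finally, $\nm{F}_{\BMO}=\sup_I|I|^{-1}\int_I|F-F_I|$, where $I$ runs over the arcs of $\TT$ and $F_I$ is the mean of $F$ on $I$.

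\subsection{Preliminaries}

We use two standard facts about independent centered random vectors $X_k$ in a normed space \cite[Lemma 6.3 and Theorem 4.4]{LT}. \emph{Symmetrization} says that $\E\nm{\sum X_k}$ and $\E\nm{\sum\varepsilon_kX_k}$ agree within a factor $2$. \emph{Contraction} says that, for symmetric $X_k$ and real $|\alpha_k|\le1$, we have $\E\nm{\sum\alpha_kX_k}\le\E\nm{\sum X_k}$. For complex $\alpha_k$ this holds with a factor $2$.

We also need four deeper results. The first is the theorem of Marcus and Pisier \cite[Chapter I]{MP}; see also \cite[Chapter 13]{LT}.

\begin{lemma}\label{mp}
For $\bb\in\CC^n$ we have $\mP(\bb)\asymp\mJ(\bb)\asymp\nm{\bb}_{\ell_2}+\Sigma(\bb)$. If $\xi_k$ are independent random variables with $\E|\xi_k|^2\le1$, then $\E\,\mP\big((b_k\xi_k)_k\big)\lesssim\mJ(\bb)$.
\end{lemma}

The second combines the Bernoulli theorem of Bednorz and Lata{\l}a \cite[Theorem 1.1]{BL} with Talagrand's majorizing measure theorem \cite[Chapter 2]{Tal}. Below, $\dist$ is the Euclidean distance.

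\begin{lemma}\label{bern}
Let $\mC\subset\CC^N$ be bounded and nonempty, and let $\beta(\mC)=\E\sup_{\bv\in\mC}|\sum_k\varepsilon_kv_k|$. There are a set $\mC'\subset\CC^N$ and nonempty subsets $A_j\subset\mC'$ with $|A_j|\le N_j$ such that
\begin{equation*}
\sup_{\bv\in\mC}\inf_{\bv'\in\mC'}\nm{\bv-\bv'}_{\ell_1}\lesssim\beta(\mC),\qquad
\sup_{\bv\in\mC'}\Big(\nm{\bv}_{\ell_2}+\sum_{j\ge0}2^{j/2}\dist(\bv,A_j)\Big)\lesssim\beta(\mC).
\end{equation*}
\end{lemma}

The cited theorems concern real sets. We apply them in $\R^{2N}$, where the Bernoulli width of $\mC$ is at most $2\beta(\mC)$. We keep only those points of $\mC'$ that are used to approximate $\mC$, and the bound on $\nm{\bv}_{\ell_2}$ then follows from Khintchine's inequality.

The third is \cite[Theorem 1.2]{BL}. Its Gaussian version is due to Fernique \cite{Fernique}.

\begin{lemma}\label{signs}
For fixed vectors $x_1,\ldots,x_n$ in a complex Banach space $B$,
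\begin{equation*}
\E\max_\theta\Nm{\sum_k\varepsilon_k\chi_k(\theta)x_k}\lesssim\E\Nm{\sum_k\varepsilon_kx_k}+\sup_{f\in B^*,\ \nm{f}\le1}\mP\big((f(x_k))_k\big).
\end{equation*}
\end{lemma}

The fourth follows from the theorems of Nehari and Fefferman \cite[Chapter 1]{Peller}.

\begin{lemma}\label{nehari}
For $\z\in\CC^n$, the Hankel matrix $\bH(\z)=(z_{i+j+1})_{i,j\ge0}$ satisfies $\nm{\bH(\z)}_{op}\asymp\nm{\sum_{k=1}^nz_k\chi_k}_{\BMO}$.
\end{lemma}

\subsection{Vector-Valued Random Fourier Series}

This subsection proves the first ingredient.

\begin{theorem}\label{fourier}
Let $X_1,\ldots,X_n$ be independent, integrable, centered random vectors in a separable complex Banach space $B$. Then
\begin{equation*}
\E\max_\theta\Nm{\sum_k\chi_k(\theta)X_k}\asymp\E\Nm{\sum_kX_k}+\sup_{f\in B^*,\ \nm{f}\le1}\E\Nm{\sum_kf(X_k)\chi_k}_\infty.
\end{equation*}
\end{theorem}

Conditioning on the $X_k$ and applying Lemma \ref{signs} leaves the supremum over $f$ inside the expectation. The task is to move it outside. For lacunary frequencies $\mP$ is comparable to the $\ell_1$-norm, and this step is the inequality of Gin\'e and Zinn \cite{GZ}. Like them, we compare the sequence with an independent copy.

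To this end consider arrays $\bv=(v_{k,i})\in\CC^{2n}$, indexed by $1\le k\le n$ and $i\in\{0,1\}$. Put
\begin{equation*}
d_{\bv}(s,t)=\Big(\sum_{k,i}|v_{k,i}|^2|\chi_k(s)-\chi_k(t)|^2\Big)^{1/2},
\end{equation*}
and define $e_j(\bv)$ and $\Sigma(\bv)$ from this distance as before. The bounds \eqref{lip} remain valid. For $\delta\in\{0,1\}^n$ let $\bv[\delta]=(v_{k,\delta_k})_k\in\CC^n$, so that $d_{\bv[\delta]}\le d_{\bv}$. From now on $\delta$ is uniformly distributed.

The next proposition treats one array at one scale.

\begin{proposition}\label{scale}
There are an absolute integer $\tau\ge1$ and absolute constants $C_1,c_2>0$ such that, for all $\bv\in\CC^{2n}$ and $j\ge\tau$,
\begin{equation*}
\PP\Big(e_j(\bv)>\tfrac12e_{j-1}(\bv)+C_1e_{j-\tau}(\bv[\delta])\Big)\le2\exp(-c_22^j).
\end{equation*}
\end{proposition}

\begin{proof}
Write $\eta=e_j(\bv)$. We may assume $\eta>\frac12e_{j-1}(\bv)$, since otherwise the event is empty.

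\textbf{Step 1: A Separated Set in a Small Ball.} Take a maximal subset of $\TT$ whose mutual $d_{\bv}$-distances exceed $\eta/2$. It is an $\eta/2$-net, so it has more than $N_j=N_{j-1}^2$ points. On the other hand, $\TT$ is covered by $N_{j-1}$ balls of radius $2\eta$. One of these balls, with center $t_0$, therefore contains a set $S$ of exactly $N_{j-1}$ of these points. For $t\in S$ put
\begin{equation*}
w_{k,i}(t)=v_{k,i}\big(\chi_k(t)-\chi_k(t_0)\big),\qquad\text{so that}\quad\sum_{k,i}|w_{k,i}(t)|^2\le4\eta^2.
\end{equation*}

\textbf{Step 2: Its Gaussian Width Survives.} Let $g_{k,i}$ be independent complex variables whose real and imaginary parts are independent standard Gaussians. For $x\in\R^n$ define
\begin{equation*}
G_x(t)=\mathrm{Re}\sum_k\big[(1-x_k)g_{k,0}w_{k,0}(t)+x_kg_{k,1}w_{k,1}(t)\big],\qquad\Phi(x)=\E_g\max_{t\in S}G_x(t).
\end{equation*}
The function $\Phi$ is convex. By the Cauchy--Schwarz inequality,
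\begin{equation*}
|\Phi(x)-\Phi(x')|\le2\eta\,\E_g\Big(\sum_{k,i}|x_k-x_k'|^2|g_{k,i}|^2\Big)^{1/2}\le4\eta\nm{x-x'}_{\ell_2}.
\end{equation*}
At $x=(\frac12,\ldots,\frac12)$ the process $G_x$ has canonical distance $d_{\bv}/2$. Jensen's inequality and Sudakov's minoration thus give
\begin{equation*}
\E_\delta\Phi(\delta)\ge\Phi\big(\tfrac12,\ldots,\tfrac12\big)\ge c_1\eta2^{j/2}
\end{equation*}
with an absolute $c_1>0$. Talagrand's concentration inequality states that a convex $\lambda$-Lipschitz function of independent variables in $[0,1]$ deviates from its mean by more than $t$ with probability at most $2\exp(-ct^2/\lambda^2)$; see \cite[Theorem 5.2.16]{Ver}. Hence, outside an event of probability at most $2\exp(-c_22^j)$,
\begin{equation}\label{low}
\Phi(\delta)\ge\tfrac12c_1\eta2^{j/2}.
\end{equation}

\textbf{Step 3: From Width Back to Entropy.} Fix $\delta$. The process $G_\delta$ has canonical distance $d_{\bv[\delta]}$, and each $G_\delta(t)$ has standard deviation at most $2\eta$. Partition $S$ into at most $N_{j-\tau}$ sets of $d_{\bv[\delta]}$-diameter at most $2e_{j-\tau}(\bv[\delta])$. Choose a point in each set, and let $\pi(t)$ be the point chosen in the set containing $t$. The expected maximum of $N$ centered Gaussian variables with standard deviations at most $\sigma$ is at most $\sigma\sqrt{2\log N}$. Therefore
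\begin{align*}
\Phi(\delta)&\le\E_g\max_{t\in S}G_\delta(\pi(t))+\E_g\max_{t\in S}\big[G_\delta(t)-G_\delta(\pi(t))\big]\\
&\le3\eta2^{(j-\tau)/2}+2\cdot2^{j/2}e_{j-\tau}(\bv[\delta]).
\end{align*}
Choose $\tau$ with $3\cdot2^{-\tau/2}\le c_1/4$. Then \eqref{low} implies $\eta\le(8/c_1)e_{j-\tau}(\bv[\delta])$, and we take $C_1=8/c_1$.
\end{proof}

The failure probability at scale $j$ is small enough for a union bound over the nets of Lemma \ref{bern}. This makes the comparison uniform.

\begin{proposition}\label{uniform}
There is an absolute constant $C_2$ such that, for every bounded nonempty $\mC\subset\CC^{2n}$,
\begin{equation*}
\E_\delta\sup_{\bv\in\mC}\Big[\mP(\bv[1-\delta])-C_2\mP(\bv[\delta])\Big]\lesssim\beta(\mC).
\end{equation*}
\end{proposition}

\begin{proof}
Write $\beta=\beta(\mC)$, and take $\mC'$ and $A_j$ from Lemma \ref{bern}. Since $\mP$ is a norm dominated by the $\ell_1$-norm, it suffices to bound the supremum over $\mC'$ by a multiple of $\beta$.

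Fix an absolute integer $s\ge\tau$ with $2^{-s}\log2\le c_2/2$. For $j\ge s$ put
\begin{equation*}
D_j(\bv)=\Big(e_j(\bv)-\tfrac12e_{j-1}(\bv)-C_1e_{j-\tau}(\bv[\delta])\Big)_+.
\end{equation*}
By \eqref{lip}, $D_j\lesssim\beta$ on $\mC'$. Proposition \ref{scale} and a union bound give
\begin{equation*}
\E_\delta\max_{A_{j-s}}D_j\lesssim\beta N_{j-s}\exp(-c_22^j)\le\beta\exp(-c_22^{j-1}).
\end{equation*}
Again by \eqref{lip}, $D_j(\bv)\le\max_{A_{j-s}}D_j+(3+2C_1)\dist(\bv,A_{j-s})$. Consequently,
\begin{equation*}
R:=\sup_{\bv\in\mC'}\sum_{j\ge s}2^{j/2}D_j(\bv)\qquad\text{satisfies}\qquad\E_\delta R\lesssim\beta.
\end{equation*}

Let $\bv\in\mC'$. Multiply the inequality
\begin{equation*}
e_j(\bv)\le\tfrac12e_{j-1}(\bv)+C_1e_{j-\tau}(\bv[\delta])+D_j(\bv)
\end{equation*}
by $2^{j/2}$ and sum over $j\ge s$. Bounding the terms with $j<s$ by \eqref{lip}, we get
\begin{equation*}
\Sigma(\bv)\le C\beta+2^{-1/2}\Sigma(\bv)+C_12^{\tau/2}\Sigma(\bv[\delta])+R.
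\end{equation*}
As $\Sigma(\bv)$ is finite, the second term can be absorbed on the left. Now $d_{\bv[1-\delta]}\le d_{\bv}$, and two applications of Lemma \ref{mp} yield
\begin{equation*}
\mP(\bv[1-\delta])\lesssim\nm{\bv}_{\ell_2}+\Sigma(\bv)\lesssim\beta+R+\Sigma(\bv[\delta])\lesssim\beta+R+\mP(\bv[\delta]).
\end{equation*}
Let $C_2$ be the resulting constant, and take the supremum over $\bv$ and the expectation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fourier}]
Each term on the right is at most the left side. For the converse we may assume, by symmetrization, that the $X_k$ are symmetric. Write $f(X)=(f(X_k))_k$; all suprema below are over the unit ball of $B^*$. Replacing $X_k$ by $\varepsilon_kX_k$ and applying Lemma \ref{signs} conditionally, we obtain
\begin{equation}\label{cond}
\E\max_\theta\Nm{\sum_k\chi_k(\theta)X_k}\lesssim\E\Nm{\sum_kX_k}+\E\sup_f\mP(f(X)).
\end{equation}
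Let $X'$ be an independent copy of $X$. By Jensen's inequality,
\begin{equation}\label{copy}
\E\sup_f\mP(f(X))\le\E\sup_f\Big[\mP(f(X))-C_2\mP(f(X'))\Big]+C_2\sup_f\E\,\mP(f(X')).
\end{equation}
By symmetry, $\E\,\mP(f(X'))=\E\nm{\sum_kf(X_k)\chi_k}_\infty$, so the last term has the required form.

Put $X_{k,0}=X_k$ and $X_{k,1}=X_k'$, and take $\delta$ independent of them. The pair of sequences $\big((X_{k,1-\delta_k})_k,(X_{k,\delta_k})_k\big)$ has the same law as $(X,X')$. Condition on all $X_{k,i}$ and apply Proposition \ref{uniform} to $\mC=\{(f(X_{k,i}))_{k,i}:\nm{f}\le1\}$. The first term on the right of \eqref{copy} is then at most a constant times
\begin{equation*}
\E\beta(\mC)=\E\Nm{\sum_{k,i}\varepsilon_{k,i}X_{k,i}}\le2\,\E\Nm{\sum_kX_k}.
\end{equation*}
Substituting in \eqref{copy} and \eqref{cond} completes the proof.
\end{proof}

\subsection{Toeplitz Structure and Local Oscillation}

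In this subsection $z_1,\ldots,z_n$ are independent, integrable and symmetric. Triangular truncation is not bounded in the spectral norm uniformly in $n$. For our random matrices, however, it is harmless.

\begin{proposition}\label{tri}
We have $\E\nm{\bT(\z)}_{op}\asymp\E\nm{\bH(\z)}_{op}$.
\end{proposition}

\begin{proof}
Let $\bU$ be the upper triangular part of $\bT=\bT(\z)$, including the diagonal. Reversing its columns gives the nonzero corner of $\bH(\z)$, so $\nm{\bU}_{op}=\nm{\bH(\z)}_{op}$. From $\bT=\bU+\bU^{\mathsf T}-z_n\pmb I$ we get $\nm{\bT}_{op}\le3\nm{\bU}_{op}$.

For $k<n$, let $\pmb B_k$ have entries $1$ on the upper diagonal of length $k$, $-1$ on the lower one, and $0$ elsewhere. With $\pmb D_\theta=\mathrm{diag}(e^{\ii j\theta})_{j=1}^n$,
\begin{equation*}
\frac1{2\ii}\big(\pmb D_\theta^*\bT\pmb D_\theta-\pmb D_\theta\bT\pmb D_\theta^*\big)=\sum_{k<n}\sin\big((n-k)\theta\big)z_k\pmb B_k,
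\end{equation*}
and the left side has norm at most $\nm{\bT}_{op}$. By symmetry, replacing each sine by its absolute value does not change the law of the right side. These absolute values have mean $2/\pi$ over $\theta$, and $\sum_{k<n}z_k\pmb B_k=\bU-\bU^{\mathsf T}$. Jensen's inequality gives $\E\nm{\bU-\bU^{\mathsf T}}_{op}\le\frac\pi2\E\nm{\bT}_{op}$. Since $2\bU=\bT+(\bU-\bU^{\mathsf T})+z_n\pmb I$ and $|z_n|\le\nm{\bT}_{op}$, we conclude that $\E\nm{\bU}_{op}\le2\E\nm{\bT}_{op}$.
\end{proof}

We next introduce the space to which Theorem \ref{fourier} will be applied. Let $B$ be the span of $\chi_1,\ldots,\chi_n$, normed by the mean oscillation at the origin:
\begin{equation*}
\nm{F}_{\#}=\sup_{I=[-\rho,\rho],\ 0<\rho\le\pi}\ \frac1{|I|}\int_I|F-F_I|.
\end{equation*}
Every arc is a translate of one centered at the origin. Hence, for $F=\sum_kz_k\chi_k$,
\begin{equation}\label{translate}
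\nm{F}_{\BMO}=\max_\theta\nm{F(\cdot+\theta)}_{\#}=\max_\theta\Nm{\sum_k\chi_k(\theta)\,z_k\chi_k}_{\#}.
\end{equation}
The following proposition contains the second and third ingredients.

\begin{proposition}\label{local}
We have
\begin{gather}
\E\Nm{\sum_kz_k\chi_k}_{\#}\lesssim\E\nm{\z}_{\ell_2},\label{strong}\\
\sup_{f\in B^*,\ \nm{f}\le1}\E\Nm{\sum_kf(\chi_k)z_k\chi_k}_\infty\lesssim\max_L\Lambda_L(\z).\label{weak}
\end{gather}
\end{proposition}

\begin{proof}
\textbf{Step 1: The Maximal Function.} Let $F=\sum_kz_k\chi_k$, and let $F^*$ be its Hardy--Littlewood maximal function. By contraction, for every $\theta$,
\begin{equation*}
\E\nm{F}_{\#}\le2\,\E\nm{F(\cdot+\theta)}_{\#}\le4\,\E F^*(\theta).
\end{equation*}
Integrating over $\theta$ and using $\nm{F^*}_{L^2(\mu)}\lesssim\nm{F}_{L^2(\mu)}=\nm{\z}_{\ell_2}$ proves \eqref{strong}.

\textbf{Step 2: Norming Functionals.} The norm $\nm{F}_{\#}$ is the supremum of $|\int F\phi\,dt|$ over the functions
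\begin{equation*}
\phi=|I|^{-1}(\psi-\psi_I)\mathbf 1_I,\qquad I=[-\rho,\rho],\quad0<\rho\le\pi,\quad|\psi|\le1.
\end{equation*}
The unit ball of $B^*$ is therefore the closed absolutely convex hull of these functionals. The expectation in \eqref{weak} is a seminorm in $f$, so it suffices to bound it for one such functional.

We have $\int\phi=0$, $\int|\phi|^2\le1/(2\rho)$ and $\int|\phi|\le1$. For real $x$ put $\omega(x)=\int\phi(t)e^{\ii xt}dt$, so that $f(\chi_k)=\omega(k)$. The vanishing mean and Plancherel's theorem give
\begin{equation}\label{omega}
|\omega(x)|\le\rho|x|,\qquad\int_\R|\omega|^2\le\frac\pi\rho,\qquad\int_\R|\omega'|^2\le\pi\rho.
\end{equation}

\textbf{Step 3: Block Majorization.} Choose $L$ with $\pi/2<L\rho\le\pi$. For $q\ge1$ let $u_q$ be the maximum of $|\omega|$ on $J_q=[qL,(q+1)L]$. Then $u_q\le L^{-1}\int_{J_q}|\omega|+\int_{J_q}|\omega'|$, and by \eqref{omega},
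\begin{equation*}
\sum_{q\ge1}u_q^2\le\frac2L\int_\R|\omega|^2+2L\int_\R|\omega'|^2\le4+2\pi^2\le25.
\end{equation*}
By contraction, the terms with $k\ge L$ contribute at most $10\Lambda_L(\z)$ to \eqref{weak}.

The remaining indices lie in the intervals $[M,2M)$ with $M<L$, where $|\omega(k)|\le2\pi M/L$. Such an interval is the block $q=1$ at scale $M$, so it contributes at most $4\pi(M/L)\Lambda_M(\z)$. Since $\sum_{M<L}M/L\le1$, this proves \eqref{weak}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By symmetrization, replacing $z_k$ with $\varepsilon_kz_k$ changes each term of \eqref{formula} by a factor of at most $2$. We may thus assume that the $z_k$ are symmetric.

For the upper bound, Proposition \ref{tri}, Lemma \ref{nehari} and \eqref{translate} give
\begin{equation}\label{chain}
\E\nm{\bT(\z)}_{op}\asymp\E\Nm{\sum_kz_k\chi_k}_{\BMO}=\E\max_\theta\Nm{\sum_k\chi_k(\theta)X_k}_{\#},\qquad X_k=z_k\chi_k\in B.
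\end{equation}
Theorem \ref{fourier} bounds the last expression by a constant times the sum of the left sides of \eqref{strong} and \eqref{weak}. Proposition \ref{local} then gives the upper bound in \eqref{formula}.

For the lower bound, the first row of $\bT(\z)$ shows that $\nm{\bT(\z)}_{op}\ge\nm{\z}_{\ell_2}$. Now fix $L$ and $\bu\in\mU$, and for $i,j\ge0$ define
\begin{equation*}
x_i=L^{-1/2}\mathbf 1_{\{i<L\}},\qquad y_j=L^{-1/2}\big(u_{\lfloor j/L\rfloor}+u_{\lfloor j/L\rfloor+1}\big),\qquad w_k=\sum_{i+j+1=k}x_iy_j.
\end{equation*}
Then $\nm{x}_{\ell_2}=1$ and $\nm{y}_{\ell_2}\le2$. Hence, for every $\theta$,
\begin{equation*}
\Big|\sum_kw_kz_k\chi_k(\theta)\Big|=\Big|\sum_{i,j}z_{i+j+1}\,x_i\chi_i(\theta)\,y_j\chi_{j+1}(\theta)\Big|\le2\nm{\bH(\z)}_{op}.
\end{equation*}
Suppose $\lfloor k/L\rfloor=q\ge1$ and $0\le i<L$. Then $j=k-1-i$ satisfies $\lfloor j/L\rfloor\in\{q-1,q\}$, so $y_j\ge L^{-1/2}u_q$. It follows that $w_k\ge u_{\lfloor k/L\rfloor}$ for all $k$. By contraction, $\Lambda_L(\z)\le2\E\nm{\bH(\z)}_{op}$, and Proposition \ref{tri} finishes the proof.\qed

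\begin{proof}[Proof of Corollary \ref{cor}]
Jensen's inequality gives $\kappa\nm{\ba}_{\ell_2}\le\E\nm{\z}_{\ell_2}\le\nm{\ba}_{\ell_2}$. Contraction and Jensen's inequality give $\E\,\mP((b_k\xi_k)_k)\gtrsim\kappa\mP(\bb)$ for every $\bb$. By symmetrization and Lemma \ref{mp},
\begin{equation}\label{LG}
\kappa\,\Gamma_L(\ba)\lesssim\Lambda_L(\z)\lesssim\Gamma_L(\ba),
\end{equation}
which proves the first assertion.

For the second we use the Salem--Zygmund estimates, which are special cases of Lemma \ref{mp}. They state that $\mP(\bb)\lesssim\sqrt{\log2M}\,\nm{\bb}_{\ell_2}$ if $\bb$ is supported in $[M,2M)$, and that $\mP(\mathbf 1_{[M,2M)})\asymp\sqrt{M\log2M}$. Let $A=\sup_{k\ge L}|a_k|\sqrt{k\log2k}$. For $M\ge L$ and $\bu\in\mU$, the part of $(u_{\lfloor k/L\rfloor}a_k)_k$ in $[M,2M)$ has squared $\ell_2$-norm at most $LA^2/(M\log2M)$. The triangle inequality for $\mP$ then gives $\Gamma_L(\ba)\lesssim A\sum_{M\ge L}\sqrt{L/M}\lesssim A$. If $|a_k|$ is nonincreasing, the choice $u_1=1$ and contraction give a lower bound. Altogether,
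\begin{equation}\label{mono}
|a_{2L-1}|\sqrt{L\log2L}\lesssim\Gamma_L(\ba)\lesssim\sup_{k\ge L}|a_k|\sqrt{k\log2k}.
\end{equation}
It remains to note that every $k\ge1$ satisfies $2L-1\le k<4L-1$ for some $L$.
\end{proof}

\begin{remark}\label{example}
Let $h\ge1$ be an integer and $L=4^{h^2+1}$. Let $z_k$ be a random sign when $k=2^pL+4^{(p-1)h+i}$ with $1\le p,i\le h$, and $0$ otherwise. Reducing modulo $L$ shows that these $h^2$ frequencies satisfy no nontrivial relation with coefficients in $\{0,\pm1,\pm2\}$. By the usual Riesz product argument, $\mP\asymp\nm{\cdot}_{\ell_1}$ on sequences supported on them. At scale $L$ they occupy $h$ blocks, and equal weights give $\Lambda_L(\z)\gtrsim h^{3/2}$. At any scale, a block with $q\ge1$ lies in one interval $[M,2M)$ and so contains at most $h$ of them. The Cauchy--Schwarz inequality then bounds every $\Lambda_M(\z)$ by $h^{3/2}$. Thus $\E\nm{\bT(\z)}_{op}\asymp h^{3/2}$, while $\nm{\z}_{\ell_2}=h$ and $\E\nm{\sum_kz_k\chi_k}_\infty\asymp h^2$.
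\end{remark}

\subsection{Proof of Theorem \ref{bmo}}

By the three series theorem, the first condition in \eqref{crit} is equivalent to $F\in H^2$ almost surely. It is therefore necessary, and we assume it. Then $z_k=\tilde z_k$ for all large $k$, almost surely. Adding a polynomial affects neither conclusion, so we may assume $|z_k|\le1$. Write
\begin{equation*}
F_M=\sum_{k\ge M}z_k\chi_k,\qquad F_{M,n}=\sum_{k=M}^nz_k\chi_k,
\end{equation*}
and identify $F$ with $F_1$.

\textbf{Step 1: The Norm of a Tail.} The polynomial $F_{M,n}$ is the average of $F_M$ and the series obtained from it by changing the signs of the $z_k$ with $k>n$. These two series have the same law. Hence
\begin{equation}\label{flip}
\E\nm{F_{M,n}}_{\BMO}\le\E\nm{F_M}_{\BMO},\qquad\PP\big(\nm{F_{1,n}}_{\BMO}>t\big)\le2\,\PP\big(\nm{F}_{\BMO}>t\big).
\end{equation}
The $\BMO$ norm is lower semicontinuous under convergence in $L^2$. By Fatou's lemma and \eqref{flip}, $\E\nm{F_M}_{\BMO}=\sup_n\E\nm{F_{M,n}}_{\BMO}$.

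For $L\ge M$, deleting the coefficients with $k<M$ does not change $\Lambda_L$. For $L<M$ and $\bu\in\mU$, put $u_0'=0$ and $u'_p=\max\{u_q:pM\le qL<(p+1)M\}$ for $p\ge1$. Then $\bu'\in\mU$ and $u_{\lfloor k/L\rfloor}\le u'_{\lfloor k/M\rfloor}$ for $k\ge M$. By contraction, the value of $\Lambda_L$ after the deletion is at most $\Lambda_M(\z)$. Applying Theorem \ref{main} and \eqref{chain} to $F_{M,n}$ and letting $n\to\infty$, we obtain
\begin{equation}\label{tail}
\E\nm{F_M}_{\BMO}\asymp\E\Big(\sum_{k\ge M}|z_k|^2\Big)^{1/2}+\sup_{L\ge M}\Lambda_L(\z).
\end{equation}
The first term on the right is finite and tends to $0$ as $M\to\infty$.

\textbf{Step 2: Bounded Mean Oscillation.} If \eqref{crit} holds, then \eqref{tail} with $M=1$ shows that $F\in\mathrm{BMOA}$ almost surely. Conversely, suppose $\nm{F}_{\BMO}<\infty$ almost surely. By \eqref{flip}, the norms $\nm{F_{1,n}}_{\BMO}$ are bounded in probability. The summands $z_k\chi_k$ are independent and symmetric, and have $\BMO$ norm at most $2$. The Hoffmann-J{\o}rgensen inequality \cite[Proposition 6.8]{LT} therefore gives $\sup_n\E\nm{F_{1,n}}_{\BMO}<\infty$. So $\E\nm{F}_{\BMO}<\infty$, and \eqref{tail} yields \eqref{crit}.

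\textbf{Step 3: Vanishing Mean Oscillation.} If $\Lambda_L(\z)\to0$, then \eqref{tail} and Fatou's lemma give $\liminf_M\nm{F_M}_{\BMO}=0$ almost surely. Hence $F\in\mathrm{VMOA}$.

Conversely, let $F\in\mathrm{VMOA}$ almost surely. Its Fej\'er means $\sigma_MF$, of degree less than $M$, converge to $F$ in $\BMO$ norm. Also $\nm{F-\sigma_MF}_{\BMO}\le2\nm{F}_{\BMO}$, which is integrable by Step 2. Thus $\E\nm{F-\sigma_MF}_{\BMO}\to0$. Changing the signs of the $z_k$ with $k<M$ and averaging shows that $\E\nm{F_M}_{\BMO}\le\E\nm{F-\sigma_MF}_{\BMO}$. Now \eqref{tail} gives $\Lambda_L(\z)\to0$.

\textbf{Step 4: Finite Variance.} Return to the untruncated variables, and let $z_k=a_k\xi_k$ satisfy \eqref{mom}. The Paley--Zygmund inequality gives $\PP(|\xi_k|\ge\kappa/2)\ge\kappa^2/4$. Hence the first condition in \eqref{crit} is equivalent to $\ba\in\ell_2$. In that case
\begin{equation*}
\sum_{k\ge L}\E|z_k-\tilde z_k|\le\sum_{k\ge L}|a_k|^2\longrightarrow0,
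\end{equation*}
and $\Lambda_L(\z)$ and $\Lambda_L(\tilde{\z})$ differ by at most this amount. The last assertion follows from \eqref{LG}.\qed

\subsection{Rank-One Measurements}\label{back}

We finally return to the matrix \eqref{W}. Its diagonals are dependent, so Theorem \ref{main} does not apply directly. Corollary \ref{cor} with $a_k=\sqrt{m/k}$ suggests the order $\sqrt{m\log n}$, and a direct argument confirms it.

\begin{proposition}\label{rankone}
Let $n\ge2$, and let the entries of $\pmb{\xi}_1,\ldots,\pmb{\xi}_m\in\R^n$ be independent, with mean $0$, variance $1$ and subgaussian norm at most $K$. Then
\begin{equation*}
K^{-4}\sqrt{m\log n}\lesssim\E\nm{\bW}_{op}\lesssim K^2\big(\sqrt{m\log n}+\log n\big).
\end{equation*}
\end{proposition}

\begin{proof}
We have $\bW=\bT(\z)$ with $z_k=k^{-1}\sum_{s=1}^m\sum_{i=1}^k(\xi_{s,i}\xi_{s,i+n-k}-\mathbf 1_{\{k=n\}})$.

\textbf{Step 1: A Square Function.} Let $J=\lfloor\log_2n\rfloor+1$. For $0\le j<J$ put $Q_j=\sum_{2^j\le k<2^{j+1}}z_k\chi_k$, and let $Q=(\sum_j|Q_j|^2)^{1/2}$. For unit vectors $x,y$ put $\hat x_j=\sum_{0\le i<2^j}x_i\overline{\chi_i}$ and $\hat x_{-1}=0$, and define $\hat y_j$ likewise. Comparing frequencies gives
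\begin{align*}
x^{\mathsf T}\bH(\z)y&=\sum_j\int Q_j\overline{\chi_1}\,\big(\hat x_{j+1}\hat y_{j+1}-\hat x_{j-1}\hat y_{j-1}\big)\,d\mu\\
&=\sum_j\int Q_j\overline{\chi_1}\,\big[(\hat x_{j+1}-\hat x_{j-1})\hat y_{j+1}+\hat x_{j-1}(\hat y_{j+1}-\hat y_{j-1})\big]\,d\mu.
\end{align*}
By orthogonality, $\sum_j\nm{\hat x_{j+1}-\hat x_{j-1}}_{L^2(\mu)}^2\le2$. Kolmogorov's maximal inequality for lacunary partial sums \cite[Chapter XIII]{Zyg} gives $\nm{\sup_j|\hat x_j|}_{L^2(\mu)}\lesssim1$. The same holds for $y$. The Cauchy--Schwarz inequality, first in $j$ and then in $\theta$, yields
\begin{equation*}
\nm{\bW}_{op}\le3\nm{\bH(\z)}_{op}\lesssim\nm{Q}_\infty.
\end{equation*}

\textbf{Step 2: Union Bound.} Fix $\theta$ and a unit vector $\alpha\in\CC^J$. Then $Y=\mathrm{Re}\sum_j\alpha_jQ_j(\theta)$ has the form $\sum_s(\pmb{\xi}_s^{\mathsf T}\pmb A\pmb{\xi}_s-\mathrm{Tr}\,\pmb A)$, where
\begin{equation*}
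\nm{\pmb A}_{op}^2\le\nm{\pmb A}_F^2\le\sum_j|\alpha_j|^2\sum_{2^j\le k<2^{j+1}}\frac1k\le1.
\end{equation*}
The Hanson--Wright inequality \cite[Theorem 6.2.1]{Ver} gives
\begin{equation*}
\PP(|Y|>K^2t)\le2\exp\big(-c\min\{t^2/m,\,t\}\big).
\end{equation*}
Let $\theta$ run over $8n$ equally spaced points, and $\alpha$ over a $\frac12$-net of the unit sphere with at most $5^{2J}$ points. By Bernstein's inequality for trigonometric polynomials, $\nm{Q}_\infty$ is at most $4$ times the maximum of $|Y|$ over these pairs. Their number is polynomial in $n$, so a union bound and integration prove the upper estimate.

\textbf{Step 3: Lower Bound.} For $k<n$ we have $\E z_k^2=m/k$, and the Hanson--Wright inequality gives $(\E z_k^4)^{1/4}\lesssim K^2\sqrt{m/k}$. By H\"older's inequality, $\E|z_k|\gtrsim K^{-4}\sqrt{m/k}$. Therefore
\begin{equation*}
\E\nm{\bW}_{op}\ge\E\nm{\z}_{\ell_2}\ge\Big(\sum_{k<n}(\E|z_k|)^2\Big)^{1/2}\gtrsim K^{-4}\sqrt{m\log n}.\qedhere
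\end{equation*}
\end{proof}

Proposition \ref{rankone} can replace \cite[Theorem 3]{HL} in the descent cone argument of that paper, with no other change. The condition on the number of measurements then becomes $m\ge Cr\log n$, where $C$ depends only on the distribution of the entries of the sensing vectors.

\end{document}
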